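\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\fset}{\mathcal{F}}
\newcommand{\aset}{\mathcal{A}}
\newcommand{\gset}{\mathcal{G}}
\newcommand{\dset}{\mathcal{D}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\cng}{\mathsf{cong}}
\newcommand{\IG}{\mathsf{IG}}
\newcommand{\KL}{\mathrm{KL}}
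\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\zesn}{\mathsf{0EwSN}}

\begin{document}

\begin{titlepage}
\title{$0$-Extension with Arbitrarily Many Steiner Nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
In \emph{$0$-Extension with Steiner nodes}, the input is a weighted graph with $k$ terminals and a metric on the terminals. One must group the vertices into at most $f(k)$ clusters and extend the metric to the clusters, minimizing the weighted total length of the edges. The integrality gap of the semi-metric relaxation of this problem governs the quality of contraction-based flow sparsifiers. Chen and Tan proved that the gap is $\Omega(\log\log k)$ for $f(k)=O(k\log^{1-\eps}k)$. Chen, Tan and Yang later proved a lower bound of $\Omega((\log k)^{0.3})$ for contraction-based sparsifiers of a certain size $k^{1+o(1)}$. A constant gap for larger $f$ was not excluded, and no upper bound below $O(\log k/\log\log k)$ was known for any $f$.

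We prove that the gap is $\Omega(\sqrt{\log k})$ for \emph{every} function $f$. The same bound holds for the quality of contraction-based flow sparsifiers and their convex combinations, so these cannot have both constant quality and size depending only on $k$. We also prove that the gap is $O(\log k/(\log\log k)^{3/2})$ once $f$ grows fast enough, which answers a question of Chen and Tan.
\end{abstract}
\end{titlepage}

\section{Introduction}

An instance of the \emph{$0$-Extension} problem, due to Karzanov \cite{Kar}, consists of a graph $G=(V,E,c)$ with nonnegative edge weights, a set $T\subseteq V$ of $k$ \emph{terminals}, and a metric $D$ on $T$. The task is to find a map $\phi:V\to T$ that fixes $T$ and minimizes $\sum_{(u,v)\in E}c(u,v)D(\phi(u),\phi(v))$. The standard way to approximate it is to round the following relaxation.
\[
(\textsf{LP-Metric})\qquad
\min\Big\{\sum_{(u,v)\in E}c(u,v)\,\delta(u,v)\ :\ \delta\text{ is a semi-metric on $V$ that agrees with $D$ on $T$}\Big\}.
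\]
C\u{a}linescu, Karloff and Rabani \cite{CKR} placed its integrality gap between $\Omega(\sqrt{\log k})$ and $O(\log k)$. Fakcharoenphol, Harrelson, Rao and Talwar \cite{FHRT} lowered the upper bound to $O(\log k/\log\log k)$. Schwartz and Tur \cite{ST} raised the lower bound to $\Omega(\log^{2/3}k)$, and very recently Q.~Chen and Zhu \cite{CZ} raised it to $\Omega(\log^{1-\eps}k)$ for every fixed $\eps>0$.

This gap also matters for \emph{vertex sparsification}. A flow sparsifier of quality $q$ is a graph containing $T$ that routes the same terminal demands as $G$, up to a factor $q$ in congestion. It is \emph{contraction-based} if it arises by contracting the parts of a partition of $V$ (see Appendix~\ref{sec:flow} for definitions). Rounding (\textsf{LP-Metric}) gives sparsifiers on the vertex set $T$ with quality $O(\log k/\log\log k)$ \cite{Moi,LM,MM}. A central question in the area is how much better one can do with additional vertices, called \emph{Steiner nodes}, whose number depends only on $k$. To study it, Chen and Tan \cite{CT}, following Andoni, Gupta and Krauthgamer \cite{AGK}, formulated the problem below. It is parametrized by a function $f$ with $f(k)\ge k$.

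\paragraph{$0$-Extension with Steiner nodes.}
An instance of $\zesn(f)$ is again a triple $(G,T,D)$. A solution is a pair $(\fset,\delta)$, where
\begin{itemize}
\item $\fset$ is a partition of $V$ into at most $f(k)$ \emph{clusters}, none containing two terminals, and $F(u)$ denotes the cluster of $u$;
\item $\delta$ is a semi-metric on $\fset$ with $\delta(F(t),F(t'))=D(t,t')$ for all $t,t'\in T$.
\end{itemize}
Its \emph{size} is $|\fset|$, and its cost is $\cost(\fset,\delta)=\sum_{(u,v)\in E}c(u,v)\,\delta(F(u),F(v))$. We write $\IG_f(k)$ for the worst ratio, over instances with $k$ terminals, between the optimal cost and the value of (\textsf{LP-Metric}).

\medskip
Chen and Tan \cite{CT} showed that $\IG_f(k)=\Omega(\eps\log\log k)$ when $f(k)=O(k\log^{1-\eps}k)$. Chen, Tan and Yang \cite{CTY} then showed that contraction-based sparsifiers with $k\cdot2^{(\log k)^{1-c_0+\eps}}$ vertices, and their convex combinations, can require quality $(\log k)^{c_0-O(\eps)}$, where $c_0\approx0.301$. Both proofs use expanders, and both are confined to size $k^{1+o(1)}$. For unrestricted $f$, the best lower bound we are aware of is $1+10^{-18}$, proved with six terminals \cite{CT6}. Two questions were thus left open. The second is posed in \cite{CT}, and the sparsifier form of the first is raised there.
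\begin{quote}
\emph{\underline{Q1.} Is $\IG_f(k)=O(1)$ for some function $f$?}

\emph{\underline{Q2.} Is $\IG_f(k)=o(\log k/\log\log k)$ for some function $f$?}
\end{quote}

\subsection{Our Results}

We answer both questions. Our main result improves the gap in \cite{CT} exponentially and removes the restriction on $f$.

\begin{theorem}\label{thm:lower}
For every function $f$ with $f(k)\ge k$, we have $\IG_f(k)=\Omega(\sqrt{\log k})$. The implied constant does not depend on $f$, and the hard instance has $f(k)^{O(\log^3k)}$ vertices.
\end{theorem}

In the other direction, enough Steiner nodes allow one to beat the rounding of \cite{FHRT}.

\begin{theorem}\label{thm:upper}
There is a function $f$ such that $\IG_f(k)=O\big(\log k/(\log\log k)^{3/2}\big)$.
\end{theorem}

Both bounds carry over to flow sparsifiers.

\begin{corollary}\label{cor:flow}
\textnormal{(a)} For every $f$ and all large $k$, there is a graph with $k$ terminals for which every contraction-based flow sparsifier on at most $f(k)$ vertices, and every convex combination of such sparsifiers, has quality $\Omega(\sqrt{\log k})$.

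\textnormal{(b)} Every graph with $k$ terminals has a contraction-based flow sparsifier whose size is bounded by a function of $k$ and whose quality is $O\big(\log k/(\log\log k)^{3/2}\big)$.
\end{corollary}

We do not determine the exact order of $\IG_f(k)$ for fast-growing $f$: the exponent of $\log k$ lies between $1/2$ and $1$. Theorem~\ref{thm:upper} is an existence result, and its function $f$ is enormous. Corollary~\ref{cor:flow}(a) does not apply to sparsifiers that are not built from contractions.

\subsection{Technical Overview}

\paragraph{The lower bound.}
The six-terminal example of \cite{CT6} rests on the fact that a three-dimensional $\ell_\infty$ region cannot be rounded to finitely many points without some loss. We show that in dimension $N$ the loss is of order $\sqrt N$. Consider a map from a very fine $N$-dimensional torus to a metric space with a bounded number of points. We prove that, per unit of $\ell_\infty$ length, it stretches diagonal steps $\Omega(\sqrt N)$ times more than long axis-parallel steps. For real-valued maps this is an inequality of the \emph{metric cotype} kind introduced by Mendel and Naor \cite{MN}. For a general finite target, we find a scale at which three distinct values rarely occur near each other. At that scale the map behaves locally like a single cut, so the real-valued inequality applies. The scale is found by a telescoping sum, in the spirit of quantitative differentiation \cite{CKN}.

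Terminals must then force the axis-parallel steps to be long. We take $2^{O(N)}$ tori, each with one terminal attached by ``tails'' as in \cite{CKR}, and join them by short bridges in the pattern of a quotient of $\Z^N$. The number of terminals does not depend on how fine the tori are, which is why $f$ may be arbitrary.

\paragraph{The upper bound.}
We first contract the graph very finely, by a common refinement as in \cite{AGK}. By LP duality, it then suffices to bound the total displacement of any flow in the contracted graph. We do so by designing a random sketch of a vertex that changes slowly along the edges of $G$, yet reveals how far a typical flow path has progressed.

The sketch consists of noisy tests of Lipschitz functions, continued until the posterior distribution of the vertex is concentrated. This way of splitting a measure follows Austin \cite{Aus}. If at some scale the tests reveal $q$ bits about the nearest terminal and $p$ bits about the origin of the flow path, then the rounding loses a factor of roughly $\sqrt{pq}$. Here the error is controlled by chaining mutual information, as in \cite{AAV}. There are $\Theta(\log\log k)$ scales to choose from, so on average $q=O(\log k/\log\log k)$. For $p$ we gain the factor $\log\log k$ twice: once when choosing the length of the paths, by the volume-growth argument of \cite{FHRT}, and once more when choosing the scale of the tests.

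\section{Preliminaries}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. An \emph{ultrametric} is a semi-metric satisfying $\delta(x,z)\le\max\set{\delta(x,y),\delta(y,z)}$. We use the following theorem; the semi-metric case follows by identifying points at distance zero.

\begin{theorem}[\cite{FRT}]\label{thm:frt}
For every semi-metric $\delta$ on at most $B$ points, $B\ge 2$, there is a random ultrametric $\delta'$ on the same points such that $\delta'\ge\delta$ always, and $\E[\delta'(x,y)]\le O(\log B)\cdot\delta(x,y)$ for all $x,y$.
\end{theorem}

Entropy $H$, mutual information $I$ and relative entropy $\KL$ are measured in nats. For a positive function $\tau$ and a distribution $\mu$, let $\Ent_\mu(\tau)=\E_\mu[\tau\ln\tau]-\E_\mu[\tau]\ln\E_\mu[\tau]$. Besides the chain rules, we use three standard facts (see \cite{BLM}):
\begin{itemize}
\item Pinsker's inequality: $\|\mu-\nu\|_1\le\sqrt{2\KL(\mu\|\nu)}$;
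\item the entropy inequality: $\E_\mu[Z]\le\KL(\mu\|\nu)+\ln\E_\nu[e^Z]$;
\item Hoeffding's lemma: $\ln\E[e^{\beta(Z-\E Z)}]\le\beta^2b^2/8$ if $Z$ takes values in $[0,b]$.
\end{itemize}
Throughout, $k$ is larger than a suitable absolute constant.

\section{Proof of Theorem~\ref{thm:lower}}

We construct the instance in Section~\ref{sec:instance}. In Section~\ref{sec:complete} we bound the cost of its solutions using an inequality for maps with few values, which we prove in Section~\ref{sec:cotype}.

\subsection{The Hard Instance}\label{sec:instance}

Let $B=f(k)$, and set
\[
s=\Big\lfloor\sqrt{(\log k-1)/4}\Big\rfloor,\qquad N=s^2,\qquad J=\lceil N^2\log B\rceil,\qquad w=s\cdot2^J,\qquad n=sw.
\]
Fix a prime $P$ with $16^N<P<2\cdot16^N\le k$. In this section, $i$ is uniform in $\set{1,\dots,N}$ and $\xi$ is uniform in $\set{-1,0,1}^N$ whenever they appear under an expectation. The standard basis vectors are $e_1,\dots,e_N$.

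\begin{observation}\label{obs:h}
There are $h_1,\dots,h_N\in\Z_P$ such that $\sum_jz_jh_j\ne0$ for all nonzero $z\in\Z^N$ with $\|z\|_1\le2N$.
\end{observation}
\begin{proof}
There are at most $2^N\binom{3N}{N}\le16^N<P$ such vectors, and each is nonzero modulo $P$. For independent uniform $h_j$, each of the sums vanishes with probability $1/P$.
\end{proof}

The graph $G$ has a vertex $(a,x)$ for every $a\in\Z_P$ and $x\in\Z_{2n}^N$, and a terminal $t_a$ for every $a\in\Z_P$. Define the slabs $W_i=\set{x\in\Z_{2n}^N: 0\le x_i<w}$. There are three types of edges. Each type is described by a random edge, and its total weight is divided among the possible outcomes in proportion to their probabilities. In each row, $a$ is uniform in $\Z_P$.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|c|c|c}
type & endpoints & $x$ uniform in & total weight & length\\\hline
torus edge & $(a,x)$ and $(a,x+\xi)$ & $\Z_{2n}^N$ & $n$ & $1$\\
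bridge (in direction $i$) & $(a,x+ne_i)$ and $(a+h_i,x)$ & $W_i$ & $s$ & $2w$\\
tail & $t_a$ and $(a,x)$ & $W_i$ & $1$ & $n$
\end{tabular}
\end{center}
To have exactly $k$ terminals, attach $k-P$ further terminals to $t_0$ by edges of weight $0$ and length $1$. They play no further role. The graph is connected and has $B^{O(N^3)}$ vertices.

Let $D$ be the shortest-path metric on the terminals. The shortest-path metric on all vertices is feasible for (\textsf{LP-Metric}), and its value is at most
\begin{equation}\label{eq:lp}
n\cdot1+s\cdot2w+1\cdot n=4n.
\end{equation}

\begin{claim}\label{clm:far}
For all $a$ and $i$, we have $D(t_a,t_{a+sh_i})\ge sn$.
\end{claim}
\begin{proof}
Suppose that some path from $t_a$ to $t_{a+sh_i}$ has length less than $sn$. It uses fewer than $sn/(2w)=N/2$ bridges. While following the path, maintain a vector $z\in\Z^N$, initially $0$. Add $e_j$ when a bridge in direction $j$ is crossed from its first endpoint to its second, and subtract $e_j$ when it is crossed backwards. At the end, $\sum_jz_jh_j=sh_i$ and $\|z-se_i\|_1\le N/2+s\le2N$. By Observation~\ref{obs:h}, the final value of $z$ is $se_i$.

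Consider the potential $nz_i+|x_i|$. Here $|x_i|\in[0,n]$ is the distance from $x_i$ to $0$ in the cycle $\Z_{2n}$ when the path is at a vertex $(a',x)$, and it is $0$ at a terminal. The potential changes by at most $1$ along a torus edge and by at most $n$ along a tail. It is unchanged along a bridge in a direction other than $i$. Along a bridge in direction $i$, taken forwards, it goes from $nz_i+n-x_i$ to $n(z_i+1)+x_i$, a change of $2x_i<2w$. So it never changes by more than the length of the edge. But it starts at $0$ and ends at $sn$, a contradiction.
\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm:lower}}\label{sec:complete}

The following lemma is the only place where the bound on the number of clusters is used.

\begin{lemma}\label{lem:cotype}
There is an absolute constant $C_0\ge1$ with the following property. Let $\phi$ map $\Z_{2n}^N$ to a semi-metric space $(\fset,\delta)$ with at most $B$ points. For $v\in\Z^N$, let $\Delta(v)=\E_x[\delta(\phi(x),\phi(x+v))]$, with $x$ uniform in $\Z_{2n}^N$. Then
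\[\E_i[\Delta(we_i)]\le C_0\cdot\frac ws\cdot\E_\xi[\Delta(\xi)].\]
\end{lemma}

Assuming the lemma, we prove an inequality that does not even require $\delta$ to agree with $D$.

\begin{proposition}\label{prop:main}
For every partition $\fset$ of $V(G)$ into at most $B$ clusters and every semi-metric $\delta$ on $\fset$,
\[\E_{a,i}\big[\delta(F(t_a),F(t_{a+sh_i}))\big]\le2C_0\cdot\cost(\fset,\delta).\]
\end{proposition}
\begin{proof}
Write $\delta(u,v)$ for $\delta(F(u),F(v))$. Let $A_1,A_2,A_3$ be the expected $\delta$-lengths of a random torus edge, bridge and tail, so that $\cost(\fset,\delta)=nA_1+sA_2+A_3$. Choose $a$, $i$ and $x\in W_i$ uniformly, and consider the sequence
\[t_a,\ (a,x),\ (a,x+ne_i),\ (a+h_i,x),\ (a+h_i,x+ne_i),\ \dots,\ (a+sh_i,x),\ t_{a+sh_i}.\]
It consists of two random tails, $s$ random bridges, and $s$ \emph{jumps}, each distributed as the pair $(a,x),(a,x+ne_i)$.

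Split a jump into $s$ steps of the form $we_i$. For a fixed $i$, their starting points are uniform in the slabs $W_i+mwe_i$, for $0\le m<s$. These slabs are disjoint, and each is a $1/(2s)$ fraction of the torus. Let $\Delta_a$ be the function $\Delta$ of Lemma~\ref{lem:cotype} for the map $x\mapsto F((a,x))$. The expected $\delta$-length of a jump is then at most
\[2s\cdot\E_{a,i}[\Delta_a(we_i)]\le2C_0w\cdot\E_{a,\xi}[\Delta_a(\xi)]=2C_0wA_1.\]
By the triangle inequality, $\E[\delta(t_a,t_{a+sh_i})]\le2A_3+sA_2+2C_0nA_1\le2C_0\cdot\cost(\fset,\delta)$.
\end{proof}

By Claim~\ref{clm:far} and Proposition~\ref{prop:main}, every solution of size at most $f(k)$ costs at least $sn/(2C_0)$. Comparing with \eqref{eq:lp} gives $\IG_f(k)\ge s/(8C_0)=\Omega(\sqrt{\log k})$, which proves Theorem~\ref{thm:lower}.

\subsection{Proof of Lemma~\ref{lem:cotype}}\label{sec:cotype}

We begin with real-valued maps. The Fourier computation below is the one behind the metric cotype of Hilbert space \cite{MN}.

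\begin{claim}\label{clm:real}
For every integer $M\ge1$ and every $g:\Z_M^N\to\R$, with $y$ uniform in $\Z_M^N$,
\[\E_{y,i}\,|g(y+se_i)-g(y)|\le7\cdot\E_{y,\xi}\,|g(y+\xi)-g(y)|.\]
\end{claim}
\begin{proof}
By integrating over the level sets of $g$, we may assume that $g$ takes values in $\set{0,1}$. The absolute values can then be replaced by their squares. By Parseval's identity, it suffices to check the squared inequality for a single character, with frequency $\theta\in[-\pi,\pi]^N$. Its left side is $\frac1N\sum_j(2-2\cos s\theta_j)\le\min\set{4,\|\theta\|_2^2}$, because $s^2=N$.

On $[-\pi,\pi]$ we have $-\frac13\le\frac{1+2\cos\theta_j}3\le1-\frac{4\theta_j^2}{3\pi^2}$, and therefore $\big|\frac{1+2\cos\theta_j}3\big|\le e^{-\theta_j^2/10}$. So the expectation on the right side is
\[2\Big(1-\prod_j\frac{1+2\cos\theta_j}3\Big)\ge2\big(1-e^{-\|\theta\|_2^2/10}\big)\ge\frac17\min\set{4,\|\theta\|_2^2}.\qedhere\]
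\end{proof}

Now fix $\phi$ as in the lemma, and put $\bar\Delta=\E_\xi[\Delta(\xi)]$. The function $\Delta$ is even and subadditive. In particular, $\Delta(e_j)\le\E[\Delta(\xi)\mid\xi_j=1]+\E[\Delta(\xi)\mid\xi_j=0]\le3\bar\Delta$, and so
\begin{equation}\label{eq:l1}
\Delta(v)\le3\|v\|_1\bar\Delta\qquad\text{for all }v\in\Z^N.
\end{equation}
For $u,v\in\Z^N$, let $\Lambda(u,v)$ be the expectation over $x$ of the \emph{smallest} of the three pairwise distances among $\phi(x)$, $\phi(x+u)$ and $\phi(x+v)$. The next claim shows that this quantity is negligible at most scales.

\begin{claim}\label{clm:triple}
For all $u,v\in\set{0,\dots,2N-1}^N$, we have $\sum_{j\ge0}2^{-j}\Lambda(2^ju,2^jv)\le O(N^2\log B)\cdot\bar\Delta$.
\end{claim}
\begin{proof}
First consider an arbitrary coloring $\chi$ of $\Z_{2n}^N$. Call a progression $(x-z,x,x+z)$ \emph{bad} if the color of $x$ differs from the colors of both other points. Let $b_\chi(z)$ be the probability of this over $x$, and let $d_\chi(z)=\Pr_x[\chi(x)\ne\chi(x+z)]$. Then $b_\chi(z)\le2d_\chi(z)-d_\chi(2z)$, and telescoping gives
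\begin{equation}\label{eq:tele}
\sum_{j\ge0}2^{-j}b_\chi(2^jz)\le2d_\chi(z).
\end{equation}

Suppose that $x,x+u,x+v$ have three distinct colors. Consider the progressions
\[(x,\ x+v,\ x+2v),\qquad(x+2v,\ x,\ x-2v),\qquad(x-2v,\ x+u,\ x+2u+2v).\]
If none is bad, we deduce in turn that $\chi(x+2v)=\chi(x+v)$, that $\chi(x-2v)=\chi(x)$, and that $\chi(x+2u+2v)=\chi(x+u)$. Exchanging $u$ and $v$ gives three more progressions. If none of these is bad either, then also $\chi(x+2u+2v)=\chi(x+v)$, a contradiction. So one of the six progressions is bad. Up to sign, their differences form the list $S=(v,2v,u+2v,u,2u,v+2u)$. Applying this argument to each pair $(2^ju,2^jv)$ and using \eqref{eq:tele}, we get
\begin{equation}\label{eq:rainbow}
\sum_{j\ge0}2^{-j}\Pr_x\big[x,\ x+2^ju,\ x+2^jv\text{ have three distinct colors}\big]\le2\sum_{z\in S}d_\chi(z).
\end{equation}

Let $\delta'$ be the random ultrametric of Theorem~\ref{thm:frt}. For $r\ge0$, the relation $\delta'\le r$ is an equivalence relation on $\fset$. Let $\chi_r(x)$ be the class of $\phi(x)$. Apply \eqref{eq:rainbow} to $\chi_r$, integrate over $r$, and take the expectation over $\delta'$. Since $\delta'\ge\delta$, the left side becomes at least $\sum_j2^{-j}\Lambda(2^ju,2^jv)$. The right side becomes at most $O(\log B)\sum_{z\in S}\Delta(z)$. Each $z\in S$ has $\|z\|_1\le6N^2$, so the claim follows from \eqref{eq:l1}.
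\end{proof}

We now apply Claim~\ref{clm:real} inside small boxes. Fold $\Z_{4N}=\set{0,\dots,4N-1}$ onto $\set{0,\dots,2N-1}$ by $\pi(y)=\min\set{y,4N-1-y}$, and apply $\pi$ to vectors coordinatewise. For $y$ uniform in $\Z_{4N}^N$, the following hold.
\begin{enumerate}
\item[(i)] For each $i$, we have $\pi(y+se_i)-\pi(y)=\pm se_i$ with probability at least $1-s/(2N)\ge1/2$.
\item[(ii)] The coordinates of $\pi(y+\xi)-\pi(y)$ are independent and lie in $\set{-1,0,1}$, and each value has probability at most $\frac13(1+\frac1N)$. So the law of this vector is at most $3$ times the law of $\xi$.
\end{enumerate}
Fix $q=2^j$. For $x\in\Z_{2n}^N$, define $g_x:\Z_{4N}^N\to\R$ by $g_x(y)=\delta\big(\phi(x),\phi(x+q\pi(y))\big)$. By the triangle inequality and (ii),
\[\E_{x,y,\xi}\,|g_x(y+\xi)-g_x(y)|\le3\,\E_\xi[\Delta(q\xi)]\le3q\bar\Delta.\]
If the smallest pairwise distance among three points $F,F',F''$ is $m$, then the triangle inequality gives $|\delta(F,F')-\delta(F,F'')|\ge\delta(F',F'')-2m$. Together with (i), this yields
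\[\E_{x,y,i}\,|g_x(y+se_i)-g_x(y)|\ge\tfrac12\E_i[\Delta(qse_i)]-2\,\E_{y,i}\big[\Lambda(q\pi(y),q\pi(y+se_i))\big].\]
Claim~\ref{clm:real}, applied to each $g_x$, therefore implies
\[2^{-j}\,\E_i[\Delta(2^jse_i)]\le42\bar\Delta+4\cdot2^{-j}\,\E_{y,i}\big[\Lambda(2^j\pi(y),2^j\pi(y+se_i))\big].\]
Average this over $j=0,\dots,J-1$. By Claim~\ref{clm:triple} and the choice $J\ge N^2\log B$, the right side averages to at most $C_0\bar\Delta$ for an absolute constant $C_0$. Hence $\E_i[\Delta(2^jse_i)]\le C_02^j\bar\Delta$ for some $j<J$. As $w$ is a multiple of $2^js$, subadditivity gives $\E_i[\Delta(we_i)]\le C_0(w/s)\bar\Delta$. This proves Lemma~\ref{lem:cotype}.

\section{Proof of Theorem~\ref{thm:upper}}

In Section~\ref{sec:scale} we reduce the theorem to a single distance scale. In Section~\ref{sec:single} we handle that scale using a lemma on random sketches, which we prove in Section~\ref{sec:sketch}. The notation of the previous section is no longer in use. We set
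\[L=\ln k,\qquad\lambda=\ln L,\qquad\alpha=L/\lambda^{3/2}.\]

\subsection{Reduction to a Single Scale}\label{sec:scale}

Let $\|\cdot\|$ be the $\ell_\infty$ norm on $\R^k$. For a weighted graph $G$ whose vertices are points of $\R^k$, and a map $\psi$ from its vertices to a normed space, define
\[\vol(G)=\sum_{(u,v)\in E}c(u,v)\|u-v\|,\qquad\cost(\psi)=\sum_{(u,v)\in E}c(u,v)\|\psi(u)-\psi(v)\|,\]
where the second sum uses the norm of the target.

\begin{lemma}\label{lem:single}
There is a function $f_0$ with the following property. Let $T\subseteq\R^k$ have at most $k$ points, and let $r>0$. Let $G$ be a weighted graph whose vertices are points within distance $r$ of $T$, and whose edges have length at most $r$. Then there is a map $\psi:V(G)\to\R^k$ with at most $f_0(k)$ values, such that $\|\psi(v)-v\|\le O(\sqrt L)\cdot r$ for all $v$, and $\cost(\psi)\le O(\alpha)\cdot\vol(G)$.
\end{lemma}

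\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $d$ be an optimal solution of (\textsf{LP-Metric}), and identify each vertex $v$ with the point $(d(v,t))_{t\in T}\in\R^k$. This preserves the distances between terminals, and $\vol(G)$ is at most the LP value. Let $A_v$ be the distance from $v$ to $T$. Choose $\zeta\in[0,1)$ uniformly, and for $m\in\Z$ put $r_m=2^{m+\zeta}$. Let $G_m$ consist of the vertices with $r_m/2<A_v\le r_m$ and the edges between them of length at most $r_m$.

We define a map $\psi$ on $V$. If $A_v=0$, let $\psi(v)=v$. Call $m$ \emph{active} if some distance between terminals lies in $(r_m,3r_m]$. There are at most $k^2$ active indices, and for these we define $\psi$ on $G_m$ by Lemma~\ref{lem:single}. For any other $m$, being within distance $r_m$ is an equivalence relation on $T$. We send each vertex of $G_m$ to a fixed representative of the class of its nearest terminal. The two ends of an edge of $G_m$ have nearest terminals within distance $3r_m$ of each other, so they have the same image.

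In all cases $\|\psi(v)-v\|\le O(\sqrt L)A_v$, and the edges of the graphs $G_m$ contribute $O(\alpha)\vol(G)$ to $\cost(\psi)$. Consider an edge $(u,v)$ with $A_u\le A_v$. If it belongs to no $G_m$, then its image has length at most $\|u-v\|+O(\sqrt L)A_v$. When $\|u-v\|\ge A_v/2$, this is $O(\sqrt L)\|u-v\|$. Otherwise, the edge belongs to no $G_m$ with probability at most $\log(A_v/A_u)=O(\|u-v\|/A_v)$. Thus $\E[\cost(\psi)]\le O(\alpha+\sqrt L)\vol(G)=O(\alpha)\vol(G)$.

Fix $\zeta$ attaining this bound. Put each terminal in a cluster of its own, group the other vertices by their image under $\psi$, and let $\delta$ be the distance between images. This is a solution of cost $\cost(\psi)$ and size at most $f(k)=2k+k^2f_0(k)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:single}}\label{sec:single}

Scale so that $r=1$, and subdivide each edge along its line segment into pieces of length at most $1/L$. This preserves $\vol(G)$, and restricting a map to the original vertices cannot increase its cost. Let $V$ be the new vertex set. For $v\in V$, let $t(v)$ be a nearest point of $T$, so that $\|v-t(v)\|\le2$. We assume $\vol(G)>0$, since otherwise $\psi(v)=t(v)$ works.

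We first cover $V$ by balls that overlap little.

\begin{claim}\label{clm:balls}
There is a family $\aset$ of at most $k^2$ balls, where $a\in\aset$ has center $z_a$ and radius $R_a\in[L^{1/4},\sqrt L]$, such that for every $v\in V$:
\begin{enumerate}
\item[(i)] some $a\in\aset$ has $\|v-z_a\|\le R_a/8$;
\item[(ii)] at most $e^{O(L/\lambda)}$ balls $a\in\aset$ have $\|v-z_a\|\le2R_a$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $n(v,R)$ be the number of points of $T$ within distance $R$ of $v$. Consider the radii $128^jL^{1/4}\le\sqrt L$ with $j\ge0$, and let $M=\Theta(\lambda)$ be their number. Call such a radius $R$ \emph{good} for $v$ if $n(v,8R)\le k^{1/M}n(v,R/16)$. The product of the $M$ ratios $n(v,8R)/n(v,R/16)$ telescopes to at most $k$, so every vertex has a good radius.

For each $R$, take a maximal set of vertices for which $R$ is good and whose pairwise distances exceed $R/8$. Add to $\aset$ the balls of radius $R$ around them. Then (i) holds by maximality. The balls of radius $R/16$ around these centers are disjoint and each meets $T$, so $|\aset|\le Mk\le k^2$. If a center $z$ is within distance $2R$ of $v$, then its ball of radius $R/16$ lies within distance $3R$ of $v$, and
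\[n(z,R/16)\ge k^{-1/M}n(z,8R)\ge k^{-1/M}n(v,3R).\]
So there are at most $k^{1/M}$ such centers for each $R$, and $Mk^{1/M}=e^{O(L/\lambda)}$ in total.
\end{proof}

For $a\in\aset$, define $g_a(v)=\min\set{\|v-z_a\|,R_a}$. A \emph{sketch} is a map $\Phi$ from $V$ to probability vectors over a finite set of outcomes. Its cost is measured in the $\ell_1$ norm.

\begin{lemma}\label{lem:sketch}
There is a number $K\ge1$, depending only on $k$, with the following property. Let $(X,A)$ be any random pair in $V\times\aset$ that always satisfies $\|X-z_A\|\le R_A$. Then there are a number $\eta\in[1,L^{1/5}]$, a sketch $\Phi$ and a real-valued function $\hat g$ such that:
\begin{enumerate}
\item[(i)] $\Phi$ has at most $K$ outcomes, and each of its coordinates is $K$-Lipschitz;
\item[(ii)] $\cost(\Phi)\le O(\alpha/\eta)\cdot\vol(G)$;
\item[(iii)] if, given $(X,A)$, the outcome $Y$ is drawn from $\Phi(X)$, then $\E\,|g_A(X)-\hat g(A,Y)|\le\eta$.
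\end{enumerate}
\end{lemma}

The pair $(X,A)$ will come from a flow in a contraction of $G$. We must therefore choose the contraction before knowing the sketch, which the next claim allows.

\begin{claim}\label{clm:partition}
There is a partition $\fset$ of $V$ into at most $f_0(k)$ clusters of diameter at most $1/4$ with the following property. For every sketch $\Phi$ satisfying Lemma~\ref{lem:sketch}(i), there is a map $\bar\Phi$, constant on each cluster, such that $\cost(\bar\Phi)\le\cost(\Phi)$ and $\|\bar\Phi(v)-\Phi(v)\|_1\le1/4$ for all $v$.
\end{claim}
\begin{proof}
In this proof, ``bounded'' means bounded in terms of $k$. Let $\eps=1/(8K)$. Since $V$ lies in $k$ cubes of side $4$ in $\R^k$, it splits into a bounded number of cells of diameter at most $\eps/(4K)$. Choose one vertex in each cell, and cover $[0,1]$ by a bounded number of closed intervals of length $\eps/2$. Prescribing an interval for the value at each chosen vertex defines a class of $K$-Lipschitz functions $V\to[0,1]$. These classes are compact, bounded in number, and cover all such functions. Two functions in the same class differ by at most $\eps$ everywhere.

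In each nonempty class choose a function $g^*$ of minimum cost. For uniform $\zeta\in[0,1)$, the rounded function $\bar g=\eps\lfloor g^*/\eps+\zeta\rfloor$ has expected cost $\cost(g^*)$. Fix $\zeta$ with $\cost(\bar g)\le\cost(g^*)$. Let $\fset$ be the common refinement of the cells and the level sets of all these functions $\bar g$. Its size is bounded. To obtain $\bar\Phi$, replace each coordinate of $\Phi$ by the function $\bar g$ of a class that contains it. The cost does not increase, and each of the at most $K$ coordinates moves by at most $2\eps$.
\end{proof}

Let $G'$ be obtained from $G$ by contracting the clusters of $\fset$, keeping parallel edges. Identify each node of $G'$ with one vertex of its cluster. Adjacent nodes are then at distance at most $1$. For $a\in\aset$, an \emph{$a$-path} is a simple path in $G'$ from a node with $g_a\le R_a/8$ to a node with $g_a=R_a$.

\begin{claim}\label{clm:lengths}
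There are lengths $\ell_e\ge0$ on the edges of $G'$ with $\sum_ec(e)\ell_e\le O(\alpha)\vol(G)$, such that for each $a\in\aset$, every $a$-path has length at least $R_a$.
\end{claim}
\begin{proof}
Let $W$ be the minimum of $\sum_ec(e)\ell_e$ under these constraints, and assume $W>0$. By LP duality, there are flow values $y_{a,\gamma}\ge0$ on the $a$-paths $\gamma$ such that $\sum y_{a,\gamma}R_a=W$ and the total flow through each edge $e$ is at most $c(e)$.

Choose $(A,\gamma)$ with probability $y_{A,\gamma}R_A/W$. For $u\in[R_A/4,3R_A/4]$, let $x(u)$ be the first node of $\gamma$ at which $g_A\ge u$. Then $u\le g_A(x(u))\le u+1<R_A$. Choose $U$ uniformly from $[R_A/4,3R_A/4]$, let $X=x(U)$, and apply Lemma~\ref{lem:sketch} to $(X,A)$. We obtain $\eta$, $\Phi$ and $\hat g$ with $\E\,|\hat g(A,Y)-U|\le\eta+1\le2\eta$.

Let $b=32\eta$, which is at most $R_A/4$, and choose $U'$ uniformly from $[R_A/4,R_A/2]$. Given $(A,\gamma)$, the densities of $U'$ and of $U'+b$ are at most twice that of $U$. By Markov's inequality, the event $\hat g(A,Y)\ge U'+b/2$ has probability at most $1/4$ when $Y$ is drawn from $\Phi(x(U'))$, and at least $3/4$ when $Y$ is drawn from $\Phi(x(U'+b))$. Hence $\E\,\|\Phi(x(U'))-\Phi(x(U'+b))\|_1\ge1$. For the map $\bar\Phi$ of Claim~\ref{clm:partition}, it follows that
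\[\E\,\big\|\bar\Phi(x(U'))-\bar\Phi(x(U'+b))\big\|_1\ge\frac12.\]
An edge of $\gamma$ lies between $x(u)$ and $x(u+b)$ exactly when the maximum of $g_A$ over the nodes preceding it lies in $[u,u+b)$. For $u=U'$, this has probability at most $4b/R_A$. By the triangle inequality and the capacity constraints,
\[\frac12\le\sum_{a,\gamma}\frac{y_{a,\gamma}R_a}{W}\cdot\frac{4b}{R_a}\sum_{(v,v')\in\gamma}\|\bar\Phi(v)-\bar\Phi(v')\|_1\le\frac{4b}{W}\cost(\bar\Phi).\]
Thus $W\le256\eta\cdot\cost(\Phi)=O(\alpha)\vol(G)$.
\end{proof}

Let $\dist_\ell$ be the shortest-path distance in $G'$ under these lengths, infinite between different components. We claim that all nodes $x,x'$ satisfy
\begin{equation}\label{eq:coarse}
\|x-x'\|\le2\,\dist_\ell(x,x')+2\sqrt L.
\end{equation}
Take a shortest simple path from $x$ to $x'$, and choose $a$ with $\|x-z_a\|\le R_a/8$. If the path has no node with $g_a=R_a$, then $\|x-x'\|\le2R_a\le2\sqrt L$. Otherwise, the first such node is within distance $R_a/8+R_a+1\le2R_a$ of $x$, and the part of the path leading to it has $\ell$-length at least $R_a$. Now \eqref{eq:coarse} follows by induction on the number of edges of the path.

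Finally, define $\psi$ on the nodes of $G'$ coordinatewise by
\[\psi(x)_j=\min_{x'}\set{x'_j+2\,\dist_\ell(x,x')},\]
and let it be constant on each cluster. By \eqref{eq:coarse}, we have $x_j-2\sqrt L\le\psi(x)_j\le x_j$, so every vertex moves by $O(\sqrt L)$. The image of an edge $e$ of $G'$ has length at most $2\ell_e$, so $\cost(\psi)\le O(\alpha)\vol(G)$. This proves Lemma~\ref{lem:single}.

\subsection{Proof of Lemma~\ref{lem:sketch}}\label{sec:sketch}

Orient the edges of $G$ arbitrarily. We first modify the pair $(X,A)$ so that it also accounts for the edges. With probability $1/2$, keep it. Otherwise, choose an edge $(u,v)$ with probability $c(u,v)\|u-v\|/\vol(G)$, and set $X=u$ and $A=\bot$, where $g_\bot\equiv0$. From now on $(X,A)$ denotes this mixture.

\paragraph{Test trees.}
Let $\gset$ be the set of $1$-Lipschitz functions $V\to[0,\sqrt L]$. It contains every $g_a$. A \emph{test} is a pair $(g,\beta)$ with $g\in\gset$ and $\beta\in[1/L,L]$. On input $v$, it uses fresh randomness and answers ``yes'' with probability
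\[\tau(v)=\tfrac12e^{\beta(g(v)-\sqrt L)}.\]
A \emph{test tree} is a finite binary decision tree with a test at each internal node. It defines a sketch, in which $\Phi(v)$ is the distribution of the leaf reached on input $v$. Each coordinate of $\Phi$ is a product of $L$-Lipschitz functions with values in $[0,1]$, one for each test on the way to the leaf. So property (i) of the lemma holds as long as the depth is bounded in terms of $k$.

For a node $y$, let $\mu_y$ be the law of $X$ conditioned on reaching $y$ on input $X$. Writing $\beta_y,\tau_y$ for the data of the test at $y$, define the \emph{energy}
\[\en(v)=\sum_{y\text{ internal}}\Pr[\text{$y$ is reached on input $v$}]\cdot\beta_y^2\,\tau_y(v).\]

\begin{claim}\label{clm:energy}
The sketch of a test tree satisfies $\cost(\Phi)\le4\sqrt{\E[\en(X)]}\cdot\vol(G)$.
\end{claim}
\begin{proof}
Fix an edge $(u,v)$ and a test. We have $\tau(v)=e^z\tau(u)$, where $|z|\le\beta\|u-v\|\le1$. The relative entropy between the answers on $u$ and on $v$ is at most their $\chi^2$-divergence, which is
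\[\frac{(\tau(u)-\tau(v))^2}{\tau(v)(1-\tau(v))}\le8\tau(u)\sinh^2(z/2)\le3\beta^2\tau(u)\|u-v\|^2.\]
The chain rule gives $\KL(\Phi(u)\|\Phi(v))\le3\en(u)\|u-v\|^2$. By Pinsker's inequality, $\|\Phi(u)-\Phi(v)\|_1\le\sqrt{6\en(u)}\,\|u-v\|$. Summing over the edges and using Jensen's inequality,
\[\cost(\Phi)\le\sqrt{6\,\E[\en(X)\mid A=\bot]}\cdot\vol(G)\le\sqrt{12\,\E[\en(X)]}\cdot\vol(G).\qedhere\]
\end{proof}

Call a distribution $\mu$ on $V$ \emph{$\rho$-concentrated} if, for all $g\in\gset$ and $\beta\in[1,L]$,
\[\frac1\beta\ln\E_\mu\big[e^{\beta|g-\E_\mu g|}\big]\le\frac{\beta\rho^2}L+10\lambda.\]
The next claim shows that the posterior can be made concentrated, at an energy cost proportional to the information gained about the nearest terminal.

\begin{claim}\label{clm:refine}
Let $\rho\ge1$. Any test tree can be extended below its leaves, increasing its depth by an amount bounded in terms of $k$, so that the following hold. Let $Y$ and $Y'$ be the old and the new leaf reached on input $X$. Then $\mu_{Y'}$ is $\rho$-concentrated with probability at least $1-L^{-2}$, and $\E[\en(X)]$ increases by at most $(L/\rho^2)\cdot I(t(X);Y'\mid Y)$.
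\end{claim}
\begin{proof}
Call a test \emph{useful} for $\mu$ if $\Ent_\mu(\tau)\ge(\beta^2\rho^2/L+4\beta)\,\E_\mu[\tau]$.

Suppose first that no test is useful for $\mu$. We show by Herbst's argument that $\mu$ is $\rho$-concentrated. For $g\in\gset$, let $\kappa(\beta)=\frac1\beta\ln\E_\mu[e^{\beta(g-\E_\mu g)}]$. Hoeffding's lemma gives $\kappa(1/L)\le1/8$, and on $[1/L,L]$ we have
\[\kappa'(\beta)=\frac{\Ent_\mu(e^{\beta g})}{\beta^2\,\E_\mu[e^{\beta g}]}\le\frac{\rho^2}L+\frac4\beta.\]
So $\kappa(\beta)\le\beta\rho^2/L+8\lambda+1/8$. The same bound holds for the function $\sqrt L-g\in\gset$. Combining the two costs an additive $(\ln2)/\beta$, which is less than $1$ for $\beta\ge1$. Hence $\mu$ is $\rho$-concentrated.

Next, suppose that a useful test is applied to $X\sim\mu$, and let $Z$ be its answer. Put $\bar\tau=\E_\mu[\tau\mid t(X)]$. Vertices with the same nearest terminal are within distance $4$, so $\tau\le e^{4\beta}\bar\tau$. Therefore
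\begin{equation}\label{eq:gain}
I(t(X);Z)=\Ent_\mu(\bar\tau)+\Ent_\mu(1-\bar\tau)\ge\Ent_\mu(\tau)-\E_\mu\Big[\tau\ln\frac\tau{\bar\tau}\Big]\ge\frac{\rho^2}L\,\beta^2\,\E_\mu[\tau].
\end{equation}
In particular, this is at least $\eps_0=\frac12L^{-3}e^{-L^{3/2}}$.

Now perform $\lceil L^3/\eps_0\rceil$ rounds. In each round, split every leaf $y$ for which $\mu_y$ has a useful test, using such a test. Summing \eqref{eq:gain} over the new internal nodes, weighted by the probability of reaching them, gives the bound on the energy by the chain rule. The probability of reaching a leaf that has a useful test does not increase from one round to the next. If it exceeded $L^{-2}$ at the end, then every round would have gained more than $\eps_0L^{-2}$ information about $t(X)$. The total would exceed $L\ge H(t(X))$, which is impossible.
\end{proof}

\paragraph{A sequence of scales.}
Let $m=\lfloor\frac1{10}\log L\rfloor=\Theta(\lambda)$, and let $\rho_j=2^{-j}L^{1/5}\ge L^{1/10}$ for $0\le j\le m$. Starting from the tree with one node, apply Claim~\ref{clm:refine} with $\rho_0,\rho_1,\dots,\rho_m$ in turn. Let $\Phi_j$ and $\en_j$ be the sketch and the energy of the $j$-th tree. Run the last tree once on input $X$, and let $Y_j$ be the leaf of the $j$-th tree that is visited. Let $Y_{-1}$ be constant, and let $Y_{m+1}=(Y_m,X)$. Each $Y_j$ determines the earlier ones. For a fixed $g\in\gset$, write
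\[M_j(g)=\E[g(X)\mid Y_j],\qquad\text{so that}\quad M_{m+1}(g)=g(X).\]
For a random function $g_Q$, the notation $M_j(g_Q)$ means that $g_Q$ is substituted into this expression \emph{after} the conditional expectation is taken.

\begin{claim}\label{clm:decouple}
Let $Q$ be a finitely supported random variable that indexes functions $g_Q\in\gset$. For all $0\le j<j'\le m+1$ and $\beta\in[1,L]$,
\[\E\,|M_{j'}(g_Q)-M_j(g_Q)|\le\frac{I(Q;Y_{j'}\mid Y_j)}\beta+\frac{\beta\rho_j^2}L+11\lambda.\]
\end{claim}
\begin{proof}
Condition on a value $Y_j=y$ for which $\mu_y$ is $\rho_j$-concentrated. For each fixed $g\in\gset$, Jensen's inequality gives $\E[e^{\beta|M_{j'}(g)-M_j(g)|}]\le\E_{\mu_y}[e^{\beta|g-\E_{\mu_y}g|}]$. Apply the entropy inequality to $\beta|M_{j'}(g_Q)-M_j(g_Q)|$, comparing the joint law of $(Q,Y_{j'})$ with the product of its marginals. After dividing by $\beta$, it bounds the conditional expectation by $I(Q;Y_{j'}\mid Y_j=y)/\beta+\beta\rho_j^2/L+10\lambda$. Now average over $y$. The values of $y$ for which $\mu_y$ is not concentrated contribute at most $L^{-2}\sqrt L\le\lambda$.
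\end{proof}

The coarsest tree already leaves little uncertainty about $A$.

\begin{claim}\label{clm:label}
$H(A\mid Y_0)=O(L/\lambda)$.
\end{claim}
\begin{proof}
For $t\in T$, let $g_t(v)=\min\{\|v-t\|,\sqrt L\}$. Apply Claim~\ref{clm:decouple} with $Q=t(X)$, $j=0$, $j'=m+1$ and $\beta=L/\rho_0$. Since $H(Q)\le L$ and $g_Q(X)\le2$, we get $\E[M_0(g_Q)]\le2+2\rho_0+11\lambda\le3L^{1/5}$.

Draw $X'$ from $\mu_{Y_0}$, independently of $(X,A)$ given $Y_0$. Then $\E[g_Q(X')]=\E[M_0(g_Q)]$. By Markov's inequality, $\|X'-X\|\le L^{1/4}$ except with probability $O(L^{-1/20})$. When this holds, either $A=\bot$ or $\|X'-z_A\|\le2R_A$. By Claim~\ref{clm:balls}(ii), that leaves $e^{O(L/\lambda)}$ possible values of $A$ given $X'$. Hence
\[H(A\mid Y_0)=H(A\mid Y_0,X')\le H(A\mid X')\le\ln2+O(L/\lambda)+O(L^{-1/20})\ln(k^2+1)=O(L/\lambda).\qedhere\]
\end{proof}

\paragraph{Choosing the scale.}
For $0\le j\le m$, define
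\[p_j=I(A;Y_{j+1}\mid Y_j),\qquad q_j=I(t(X);Y_j\mid Y_{j-1}).\]
By the chain rule and Claim~\ref{clm:label}, $\sum_jp_j=O(L/\lambda)$ and $\sum_jq_j\le L$. Apply Claim~\ref{clm:decouple} to each pair of consecutive indices $i,i+1$, with $Q=A$ and $\beta=L/(\lambda\rho_i)$. Since $11\lambda\le\rho_i/\lambda$, summing over $i\ge j$ gives
\begin{equation}\label{eq:error}
\E\,|g_A(X)-M_j(g_A)|\le\eta_j,\qquad\text{where}\quad\eta_j=\sum_{i=j}^m\rho_i\Big(\frac{\lambda p_i}L+\frac2\lambda\Big).
\end{equation}
By Claim~\ref{clm:refine}, $\E[\en_j(X)]\le\sum_{i\le j}Lq_i/\rho_i^2$. Summing geometric series, we obtain
\[\sum_{j=0}^m\frac{\eta_j}{\rho_j}\le2\sum_{i=0}^m\Big(\frac{\lambda p_i}L+\frac2\lambda\Big)=O(1),\qquad\sum_{j=0}^m\rho_j^2\,\E[\en_j(X)]\le\frac43L\sum_{i=0}^mq_i=O(L^2).\]
Since $m=\Theta(\lambda)$, some index $j$ satisfies both
\[\eta_j=O(\rho_j/\lambda)\qquad\text{and}\qquad\E[\en_j(X)]=O\big(L^2/(\lambda\rho_j^2)\big).\]

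For this $j$, take $\Phi=\Phi_j$, $\hat g(a,y)=\E_{\mu_y}[g_a]$ and $\eta=2\eta_j$. We have $1\le4\rho_j/\lambda\le\eta\le L^{1/5}$. Property (i) holds because the depth of the tree is bounded in terms of $k$. By Claim~\ref{clm:energy},
\[\cost(\Phi)\le O\Big(\frac L{\sqrt\lambda\,\rho_j}\Big)\vol(G)\le O\Big(\frac L{\lambda^{3/2}\,\eta}\Big)\vol(G),\]
which is (ii). The original pair $(X,A)$ has weight $1/2$ in the mixture, so (iii) follows from \eqref{eq:error}. This proves Lemma~\ref{lem:sketch}, and with it Theorem~\ref{thm:upper}.

\appendix
\section{Consequences for Flow Sparsifiers}\label{sec:flow}

View edge weights as capacities. A \emph{demand} $\dset$ assigns a nonnegative number to each pair of terminals. Let $\cng_G(\dset)$ be the least factor by which the capacities of $G$ must be multiplied so that $\dset$ can be routed as a multicommodity flow. By LP duality, it is the least $\kappa$ such that
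\begin{equation}\label{eq:dual}
\sum_{t,t'}\dset(t,t')\,\delta(t,t')\le\kappa\sum_{(u,v)\in E}c(u,v)\,\delta(u,v)\qquad\text{for every semi-metric $\delta$ on $V(G)$}.
\end{equation}
A graph $G'$ containing $T$ is a \emph{flow sparsifier of quality $q$} if $\cng_{G'}(\dset)\le\cng_G(\dset)\le q\cdot\cng_{G'}(\dset)$ for all $\dset$. It is \emph{contraction-based} if it is obtained by contracting the clusters of a partition that separates the terminals, keeping parallel edges. As in \cite{CTY}, a \emph{convex combination} of such graphs is formed by scaling their capacities by coefficients that sum to $1$ and gluing them at the terminals.

\begin{proof}[Proof of Corollary~\ref{cor:flow}(a)]
Take the graph $G$ of Section~\ref{sec:instance}. For every $a$ and $i$, place demand $1/(PN)$ between $t_a$ and $t_{a+sh_i}$. Using the shortest-path metric in \eqref{eq:dual}, Claim~\ref{clm:far} and \eqref{eq:lp} give $\cng_G(\dset)\ge s/4$. On the other hand, by Proposition~\ref{prop:main} and \eqref{eq:dual}, every contraction of $G$ with at most $f(k)$ vertices routes $\dset$ with congestion at most $2C_0$. So does any convex combination of such contractions, since each of them can route its own share of $\dset$. The quality is therefore at least $s/(8C_0)=\Omega(\sqrt{\log k})$.
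\end{proof}

Part (b) follows from Theorem~\ref{thm:upper}, whose proof also allows distinct terminals at distance zero, together with the following known reduction applied with $\eps=1$.

\begin{proposition}[\cite{AGK}, as formulated in {\cite[Sections 1.2 and 3]{CT6}}]
Let $G$ be a capacitated graph with $k$ terminals. Suppose that for all edge lengths $\ell$, with $D$ the induced shortest-path distance on the terminals, the instance $(G,T,D)$ has a solution of size at most $f(k)$ and cost at most $q\sum_ec(e)\ell_e$. Then for every $\eps>0$, the graph $G$ has a contraction-based flow sparsifier of quality $(1+\eps)q$ whose size is bounded in terms of $f(k)$, $k$ and $\eps$.
\end{proposition}

\end{document}
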